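\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\acr}{across}
\DeclareMathOperator{\aro}{around}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}

\title{Quantum gravity and sliding geodesics:\\ the fractal dimension is $4+\cc/3+o(\cc)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Critical Fortuin--Kasteleyn (FK) planar maps scale to Liouville quantum gravity surfaces, whose Hausdorff dimension depends on the cluster weight $q$. This dimension is known only for pure gravity, $q=1$, where it equals $4$. We compute its derivative there. In terms of the central charge $\cc$, the dimension is $4+\cc/3+o(\cc)$. Watabiki's formula, which has slope $12/35$, is therefore false for every FK model with $q\neq1$ close enough to $1$. The alternative suggested by Ding and Gwynne is correct to first order.

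The result comes from an analog of Makarov's theorem: in the conformally embedded Brownian sphere, the length measure of a geodesic has Euclidean dimension exactly one. The reason is that the two sides of a geodesic can slide past each other, and the effect of sliding is the boundary value of a holomorphic function.
\end{abstract}

\section{Introduction}

A critical FK planar map is a random planar map with a random subset of its edges, weighted by $\sqrt q$ for each loop that separates a cluster from a dual cluster. Sheffield \cite{She} encoded these maps by inventory trajectories and proved that the trajectories scale to Brownian motion. His aim was to show that for $q<4$ the maps approximate $\gamma$-Liouville quantum gravity (LQG), where $q=2+2\cos(\pi\gamma^2/2)$. Recent preprints establish this convergence in the conformal sense \cite{HY,OA1} and in the metric sense \cite{OA2}.

These results leave open the most basic number attached to the limit, its Hausdorff dimension $d_\gamma$. The only known value is $d_{\sqrt{8/3}}=4$, the dimension of the Brownian sphere. Two formulas pass through this value. The first was derived heuristically by Watabiki \cite{Wat}, and the second was put forward by Ding and Gwynne \cite{DG}:
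$$d^{\rm W}_\gamma=1+\frac{\gamma^2}4+\frac14\sqrt{(4+\gamma^2)^2+16\gamma^2},\qquad d^{\rm DG}_\gamma=2+\frac{\gamma^2}2+\frac\gamma{\sqrt6}.$$
Ding and Goswami \cite{DGo} showed that the first fails for very small $\gamma$. The FK models have $\gamma\geq\sqrt2$, however, and in that range both formulas are compatible with the best rigorous bounds we know of \cite{DG,GP1,Ang}. Simulations favor the second \cite{BB}.

We prove that $d_\gamma$ is differentiable at $\sqrt{8/3}$ and find the derivative. To our knowledge this is the first exact result on $d_\gamma$ beyond its value at that point. With $Q=2/\gamma+\gamma/2$ and $\cc=25-6Q^2$, the slopes at pure gravity compare as follows.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
 & slope in $\gamma$ & slope in $\cc$\\ \hline
Watabiki & $36/(7\sqrt6)$ & $12/35$\\ \hline
Ding--Gwynne & $5/\sqrt6$ & $1/3$\\ \hline
Theorem \ref{t.main} & $5/\sqrt6$ & $1/3$\\ \hline
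\end{tabular}
\end{center}

Section \ref{s.setup} states the theorems and Section \ref{s.proofs} proves them. The proof has two parts. One shows that the derivative is governed by the size of the field at a typical point of a geodesic, or equivalently by the Euclidean dimension of the geodesic's length measure. The other shows that this dimension is one. We cut the Brownian sphere along a geodesic and glue it back with an offset, which locally preserves the measure class. An imaginary offset inserts a flat strip, inside which Euclidean distances are comparable to lengths. The mean value property carries this fact back to real offsets. Section \ref{s.maps} gives the consequences for planar maps, and the appendix adds context.

Several ingredients have precedents. Gwynne and Pfeffer \cite{GP1} compared different $\gamma$ through the size of the field along a path. Gwynne and Miller \cite{GM} lowered the field to attract a geodesic, and Basu, Bhatia and Ganguly \cite{BBG} studied the environment seen from one. The independence of the two sides of an infinite geodesic in pure gravity appears in work of Dieuleveut \cite{Die} and Mourichoux \cite{Mou}. Miller and Qian \cite{MQ2} proved that geodesics are conformally removable; we need a related density statement. Complex offsets are borrowed from the theory of complex rotation numbers, which goes back to Arnold (see \cite{BG}). The model for Theorem \ref{t.makarov} is Makarov's theorem on harmonic measure \cite{Mak}.

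\section{Geodesics: setup and theorem statement}\label{s.setup}

\subsection{The metric}\label{ss.metric}

Let $\gamma\in(0,2)$ and $\xi=\gamma/d_\gamma$. The function $\gamma\mapsto\xi$ is continuous and strictly increasing \cite{DG}. When $\varphi$ is a Gaussian free field (GFF) plus a continuous function, the \textbf{LQG metric} $D_\varphi$ is a length metric which induces the Euclidean topology \cite{DDDF,GM} and has Hausdorff dimension $d_\gamma$ \cite{GP2}. Lengths of paths in an open set are determined by the field in that set. Adding a continuous function $f$ to $\varphi$ multiplies the length element by $e^{\xi f}$. Finally,
$$D_\varphi(r\cdot+z,r\cdot+z)=D_{\varphi(r\cdot+z)+Q\log r}.$$

For an annulus $A$, let $\acr_\varphi A$ be the least length of a crossing of $A$. Let $\aro_\varphi A$ be the infimal length of a loop in $A$ separating its boundaries. For a fixed annulus and a normalized whole-plane GFF, both have finite moments of all positive and negative orders \cite[Proposition 3.1]{DFGPS}. A \textbf{geodesic} is an isometric embedding of an interval.

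For $\gamma=\sqrt{8/3}$ we use three more published results.
\begin{enumerate}
\item[(B1)] The unit-area LQG sphere, with its metric and area measure $\mu$, is the Brownian sphere up to a scaling constant. It is determined by this metric measure space \cite{MS,GM}. If three independent samples from $\mu$ are placed at $0,1,\infty$, the law of the field modulo constants is equivalent to that of a GFF on compact subsets of $\C\setminus\{0,1\}$ \cite{AHS}.
\item[(B2)] Random walk on the Poisson--Voronoi tessellation of the Brownian sphere converges, as the intensity grows, to Brownian motion of this embedding. The convergence is in probability, modulo time change, and uniform in the starting point \cite{GMS}.
\item[(B3)] Almost surely, for every geodesic $\eta$ of the Brownian sphere, all interior times $u<v$ and all $\epsilon>0$, every geodesic whose endpoints are close enough to $\eta(u)$ and $\eta(v)$ contains $\eta([u+\epsilon,v-\epsilon])$ \cite{MQ1}.
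\end{enumerate}
Along some deterministic sequence of intensities the convergence in (B2) is almost sure, and the walk is defined locally. So there is a full-measure set of Brownian spheres with the following property. \emph{A measure-preserving, locally isometric homeomorphism between connected open subsets of any two of them is conformal or anticonformal.} Indeed, it maps Brownian motion to a time change of Brownian motion.

\subsection{Layers and dyadic squares}\label{ss.layers}

Fix a smooth radial $K\geq0$ supported in the unit disk, with $\int K^2=1$. Let $W$ be white noise on $\C\times(0,\infty)$, and put
$$\psi_j(z)=\int_{2^{-j}}^{2^{1-j}}\!\!\int r^{-3/2}K\Bigl(\frac{z-y}r\Bigr)\,W(dy,dr),\qquad \psi=\sum_{j\geq1}\psi_j .$$
We write $\psi_{\leq k}$, $\psi_{>k}$ and $\psi_{(k,l]}$ for partial sums of the layers with $j\geq1$. The same definitions apply on the torus $\mathbb T=\C/(10^4\Z)^2$.

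A dyadic square $S$ of \textbf{level} $k$ has side $2^{-k}$ and center $z_S$. Let $B_a(S)$ be the closed disk of radius $a2^{-k}$ about $z_S$, and let $A_{a,b}(S)$ be the annulus between $B_a(S)$ and $\partial B_b(S)$. We record some standard observations.
\begin{enumerate}
\item The sum of all the layers, $j\in\Z$, is a whole-plane GFF modulo constants. It differs from $\psi$ by an independent smooth Gaussian field, so the moment bounds above hold for $\psi$. The Cameron--Martin space of $\psi$ is $H^1$. Hence the GFF, the sphere field of (B1), and $\psi+f$ for Lipschitz $f$ have locally equivalent laws modulo constants. We transfer local almost sure properties of geodesics among these fields without comment.
\item The field $\psi_{>k}$ is a rescaled copy of $\psi$, and depends on the noise only within distance $2^{-k}$. Its lengths at level $k$ are distributed as $2^{-\xi Qk}$ times those of $\psi$ at level $0$.
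\item For $|a_j|\leq1$, $\lambda>0$ and a bounded set $B$, Gaussian concentration gives
\begin{equation}\label{e.gauss}
\E\exp\Bigl(\lambda\sup_B\Bigl|\sum_{j\leq n}a_j\psi_j\Bigr|\Bigr)\leq e^{C(\lambda+\lambda^2)n}.
\end{equation}
On a disk of radius $O(2^{-n})$, the supremum of $2^{-n}|\nabla\sum_{j\leq n}a_j\psi_j|$ has Gaussian tails, uniformly in $n$.
\item Fix $a<b$. By Borel--Cantelli, a.s.\ and uniformly over level $k$ squares in a bounded set,
\begin{equation}\label{e.uniform}
\acr_\psi A_{a,b}(S),\ \aro_\psi A_{a,b}(S)=2^{-\xi Qk+o(k)}e^{\xi\psi_{\leq k}(z_S)} .
\end{equation}
Moreover $\psi_{\leq k}$ oscillates by $o(k)$ on $B_b(S)$, and $|\psi_{\leq k}|\leq(2+o(1))k\log2$.
\end{enumerate}
Let $z=\eta(u)$ be an interior point of a geodesic. The geodesic needs a crossing to leave a small disk about $z$, and a surrounding loop bounds the time between any two visits to the disk. So \eqref{e.uniform} gives
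\begin{equation}\label{e.times}
\begin{gathered}
\text{the first and last times after $u$ at which $|\eta-z|=2^{-k}$}\\
\text{both equal } u+2^{-\xi Qk+o(k)}e^{\xi\psi_{\leq k}(z)},
\end{gathered}
\end{equation}
and likewise before $u$.

\subsection{Main theorems}

\begin{theorem}\label{t.main}
The function $\gamma\mapsto d_\gamma$ is differentiable at $\sqrt{8/3}$, with derivative $5/\sqrt6$. Equivalently, $d_\gamma=4+\cc/3+o(\cc)$ as $\cc\to0$.
\end{theorem}

\begin{theorem}\label{t.makarov}
Let $\gamma=\sqrt{8/3}$. Let $\ell$ be the length measure of the geodesic between two fixed points for a whole-plane GFF, and sample $z$ from $\ell$, normalized. Then
$$\frac{\log\ell(B(z,r))}{\log r}\longrightarrow1\quad\text{in probability as }r\to0,$$
where $B(z,r)$ is a Euclidean ball.
\end{theorem}

\section{Geodesics: constructions and proofs}\label{s.proofs}

From now on $\gamma=\sqrt{8/3}$, $\xi=1/\sqrt6$ and $Q=5/\sqrt6$. Other parameter values carry a prime.

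\subsection{An attraction estimate}\label{ss.attraction}

We first show that a minimizing curve spends little of its length in atypical environments. We work on $\mathbb T$, in one of two settings.
\begin{enumerate}
\item[(L)] The field is $\varphi=\sum_{j\geq1}(1+a_j/\xi)\psi_j$, where $|a_j|\leq\tau$ and $a_j=0$ for $j>n$. The competing curves are the noncontractible loops. All squares are considered, and $k_0=0$.
\item[(P)] The field is $\varphi=\psi$, and $\tau=n=0$. The competing curves are the paths from $x$ to $y$. We consider only the squares inside a fixed square $S_0$ of level $k_0$ with $x,y\notin B_{100}(S_0)$.
\end{enumerate}
Let $\LL$ be the minimal $D_\varphi$-length of a competing curve. Let $\eta$ be a measurably chosen minimizer and $\ell$ its length measure. A shortest noncontractible loop is an isometrically embedded circle, since a shortcut would produce a shorter noncontractible loop.

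In both settings
\begin{equation}\label{e.lengthbound}
\ell(S)\leq2\aro_\varphi A_{1,2}(S).
\end{equation}
To see this, surround $S$ by a simple loop of length $a$. Each excursion of $\eta$ inside the loop has length at most $a/2$, so $\eta\cap S$ has diameter at most $a$. Finally $\E\LL<\infty$. In case (P) this follows by chaining crossings and loops down to each endpoint, since $\xi Q>\xi^2/2$.

For $S$ of level $k$ put
$$\sigma(S)=2^{-\xi Qk}e^{\xi\varphi_{\leq k}(z_S)},\qquad g(S)=2^{-k}\sup_{B_{100}(S)}|\nabla\varphi_{\leq k}|.$$
Consider the competing curves that meet $B_{100}(S)$, and count only their length outside this disk. Let $H(S)$ be the event that the infimum of these lengths is at most $\LL$. This event occurs if $\eta$ meets the disk, and it implies $H(S')$ for each ancestor $S'$ of $S$.

The event is unchanged if $\LL$ is replaced by the infimal length of a competing curve avoiding the disk. It therefore depends only on the field outside the disk. Consequently
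$$w(S)=1_{H(S)}\,\sigma(S)\,e^{100g(S)}$$
is independent of the \textbf{fine noise} of $S$, by which we mean the noise of the layers $j>k$ in $B_{99}(S)$. Let $b_k$ be the sum of $\E w(S)$ over the squares of level $k$.

\begin{lemma}\label{l.attraction}
There is $\tau_0>0$ such that $b_k\leq C\,\E\LL$ whenever $\tau\leq\tau_0$, $k\geq k_0$ and $\tau(n-k)\leq1$. The constant $C$ is universal in case {\rm(L)}, and depends only on $x,y,S_0$ in case {\rm(P)}.
\end{lemma}

\begin{proof}
We claim that, for $\tau\leq\xi/2$ and any $k$,
\begin{equation}\label{e.recursion}
b_k\leq e^{Cm}\,\E\LL+e^{-m}b_{k-m}\qquad\text{if } 20\leq m\leq k-k_0\text{ and } m\geq\tau(n-k).
\end{equation}
Granting this, iterate it, using $m=20+\lceil\tau i\rceil$ at level $k-i$. We stop at a level $k'\leq k_0+21+\tau k$, and obtain
$$b_k\leq\sum_{i\geq0}e^{-i+C(21+\tau i)}\,\E\LL+e^{-(k-k')}b_{k'}.$$
Dropping the indicator gives $b_{k'}\leq e^{C(k'+1)}$. By \eqref{e.gauss}, $\E\LL\geq ce^{-C\tau n}$, and $\tau n\leq1+\tau k$. The lemma follows for small $\tau_0$.

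To prove \eqref{e.recursion}, let $S$ have level $k$ and let $S'$ be its ancestor of level $k-m$. Define
$$v(y,r)=r^{-3/2}\,1\{|y-z_S|\leq2r,\ 300\cdot2^{-k}\leq r\leq2^{m-k}\},\qquad X=\int v\,dW.$$
Then $\|v\|_2^2\leq Cm$. Subtracting $v$ from $W$ lowers $\varphi$ by a nonnegative continuous function, which is supported in $B_4(S')$ and is at least $cm$ on $B_{300}(S)$.

Let $\Lambda$ be the sum of $|X|$, the supremum over $B_{50}(S')$ of $|\varphi_{(k-m,k]}|+2^{-k}|\nabla\varphi_{(k-m,k]}|$, and the absolute values of the logarithms of
\begin{gather*}
2^{\xi Qk}\aro_{\varphi_{>k}}A_{200,300}(S),\qquad 2^{\xi Qk}\acr_{\varphi_{>k}}A_{100,200}(S),\\
2^{\xi Q(k-m)}\acr_{\varphi_{>k-m}}A_{10,11}(S').
\end{gather*}
This is a function of the fine noise of $S'$, so it is independent of $w(S')$. We have $\E e^{102\Lambda}\leq e^{Cm}$. Here the perturbation of the layers beyond $k-m$ is controlled by \eqref{e.gauss}, because $\tau(n-k+m)\leq2m$.

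Write $g'=g(S')$. Then $\sigma(S)\leq\sigma(S')e^{\xi(g'+\Lambda)}$ and $g(S)\leq2^{-m}g'+\Lambda$, so that
$$w(S)\leq w(S')\,e^{-g'+101\Lambda}.$$
For a large constant $M$ it follows that
$$\E[w(S);\,g'+\Lambda>Mm]\leq e^{-Mm}\,\E e^{102\Lambda}\,\E w(S')\leq4^{-m}e^{-m}\,\E w(S').$$
Summing over $S$ gives the last term of \eqref{e.recursion}.

Now suppose that $H(S)$ occurs and $g'+\Lambda\leq Mm$. The ratio of $\aro_\varphi A_{200,300}(S)$ to $a:=\acr_\varphi A_{100,200}(S)$ is then at most $e^{Cm}$. So for a large constant $M'$, the noise $\widetilde W=W-M'v$ admits a simple separating loop $\Gamma$ in $A_{200,300}(S)$ of length less than $a$.

Take a competing curve that meets $B_{100}(S)$ and whose original length outside that disk is less than $\LL+a$. Replace each of its excursions inside $\Gamma$ that reaches $B_{100}(S)$ by an arc of $\Gamma$. Each replacement saves at least $2a$ and costs less than $a$. The new curve has length less than $\LL$ for $\widetilde W$.

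The minimizer for $\widetilde W$ must therefore enter $B_4(S')$, where the field was changed. It then crosses $A_{10,11}(S')$, where the field was not changed. Its length measure satisfies
$$\widetilde\ell(B_{11}(S'))\geq e^{-Cm}\sigma(S')\geq e^{-C'm}w(S).$$
On $\{|X|\leq Mm\}$, the Cameron--Martin density relating $\widetilde W$ to $W$ is at most $e^{Cm}$. Hence
$$\E[w(S);\,g'+\Lambda\leq Mm]\leq e^{Cm}\,\E\ell(B_{11}(S')).$$
Summing over $S$ counts each point $O(4^m)$ times, which proves \eqref{e.recursion}.
\end{proof}

\subsection{Regular arcs}\label{ss.regular}

Let $\eta$ be a simple arc in $\C$. For a square $S$, let $I_S$ be the smallest time interval containing all visits of $\eta$ to $B_{10}(S)$. Let $\NN_k(u)$ be the number of level $k$ squares with $u\in I_S$.

\begin{definition}
The arc is \textbf{regular} if $\eta$ and its inverse are H\"older continuous, $\eta$ has finite $p$-variation for some $p<2$, and $\|\NN_k\|_\infty\leq2^{o(k)}$. It is \textbf{tame} if
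$$\liminf_{N\to\infty}\frac1N\sum_{k\leq N}\|\NN_k\|_{L^2}<\infty.$$
\end{definition}

Both properties pass to subarcs, and a locally regular compact arc is regular. A regular arc has zero area.

\begin{lemma}\label{l.regular}
Almost surely, every interior point of every geodesic lies in the interior of a regular, tame subarc.
\end{lemma}

\begin{proof}
By (B3) it suffices to treat a compact arc in the interior of the minimizer in case (P), for rational $x,y$. Finitely many admissible squares $S_0$ cover a neighborhood of this arc. H\"older continuity in both directions follows from \eqref{e.uniform}, since $Q>2$.

For each square $S$ with $I_S\neq\emptyset$, put
$$a_S=\aro_\psi A_{10,11}(S),\qquad R_S=1\vee\frac{a_S}{\acr_\psi A_{10,11}(S)}.$$
Then $|I_S|\leq a_S$. During the interval $J_S$ of length $a_S/R_S$ just after $I_S$, the geodesic stays in $B_{11}(S)$. So the intervals $J_S$ of a given level have bounded overlap.

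If $u\in I_S$ and $a_S\in[a,2a]$, then $J_S\subset[u,u+4a]$. There are thus at most $C\max R_S=2^{o(k)}$ such squares. Only $O(k)$ dyadic values of $a$ occur, so $\|\NN_k\|_\infty\leq2^{o(k)}$.

Next let $\NN^{(i)}_k$ count only the squares in class $i$, meaning $R_S\in[2^i,2^{i+1})$. Fix $S'$ in this class, and consider the $S$ in the class for which $a_S\leq a_{S'}$ and $I_S$ meets $I_{S'}$. Their intervals $J_S$ lie in an interval of length $O(a_{S'})$, so their $a_S$ sum to at most $C2^ia_{S'}$. Hence $\|\NN_k^{(i)}\|_2^2\leq C2^i\sum_{\text{class }i}a_S$, and Cauchy--Schwarz gives
$$\|\NN_k\|_2^2\leq C\sum_{S:I_S\neq\emptyset}R_S^2a_S .$$
Each summand is at most $w(S)$ times a function of the fine noise of $S$ with bounded mean. Lemma \ref{l.attraction} gives $\sup_k\E\|\NN_k\|_2^2<\infty$, and tameness follows from Fatou's lemma.

Finally, consider disjoint time intervals over each of which $\eta$ moves a distance at least $4\cdot2^{-k}$. Each contains a crossing of $A_{1,2}(S)$, where $S$ is the level $k$ square in which it starts. This crossing lies in $I_S$, so by \eqref{e.uniform} each $S$ is used at most $2^{o(k)}$ times. By a first moment bound, at most $2^{3k/2+o(k)}$ squares have $\psi_{\leq k}(z_S)<-k\log2$. For every other square the crossing takes time at least $2^{-\xi(Q+1)k-o(k)}$, and $\xi(Q+1)<3/2$. So there are at most $2^{3k/2+o(k)}$ intervals, and the $p$-variation is finite for $p>3/2$.
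\end{proof}

\subsection{Two finite energy criteria}\label{ss.energy}

For a continuous function $f$ on a compact set $\Gamma\subset\C$, let
$$e_k(f)=\sum_{S\text{ of level }k}\osc\bigl(f;\Gamma\cap B_{10}(S)\bigr)^2 .$$
The first criterion is a version of Whitney's extension theorem.

\begin{lemma}\label{l.whitney}
If $\sum_ke_k(f)<\infty$, then $f$ has a continuous extension in $H^1(\C)$ whose squared norm is at most $C(\Gamma)\bigl(\sup|f|^2+\sum_{k\geq0}e_k(f)\bigr)$.
\end{lemma}

\begin{proof}
Let $\{\theta_S\}$ be a standard smooth partition of unity at level $k$, with $\theta_S$ supported in $B_1(S)$. Put $f_k=\sum_S\theta_Sf(x_S)$, where $x_S\in\Gamma$ is nearest to $z_S$. Let $\kappa_k$ be the piecewise linear function of the distance to $\Gamma$ that is $1$ within distance $2^{-k-1}$ and $0$ beyond $2^{-k}$.

The functions $\kappa_0f_0+\sum_{i=1}^k\kappa_i(f_i-f_{i-1})$ converge uniformly to an extension of $f$. Take a point whose distance from $\Gamma$ lies in $[2^{-i-1},2^{-i}]$ with $1\leq i\leq k$, or is smaller and $i=k$. There the $k$th function has gradient at most $C2^i\osc(f;\Gamma\cap B_{10}(S))$, where $S$ is the level $i$ square containing the point. So all these functions obey the stated bound, and so does their limit.
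\end{proof}

\begin{lemma}\label{l.density}
Let $\eta$ be a regular arc and $\Omega$ an open set containing neither endpoint. Every $\chi\in C_c^\infty(\Omega)$ is an $H^1$ limit of continuous functions $\chi_m$, compactly supported in $\Omega$, for which $\chi_m\circ\eta$ is smooth.
\end{lemma}

\begin{proof}
Let $f=\chi\circ\eta$, and let $f^\epsilon$ be its mollification in time. We regard both as functions on the arc. By Jensen's inequality,
$$e_k(f^\epsilon)\leq\sup_s\sum_S\osc(f;I_S+s)^2 .$$
The intervals $I_S+s$ split into $\|\NN_k\|_\infty$ disjoint families. Now $f$ has finite $p$-variation with $p<2$, and each oscillation is $O(2^{-ck})$ by H\"older continuity. So $e_k(f^\epsilon)\leq C2^{-c'k}$ uniformly in $\epsilon$, and the same bound holds for $f$. By dominated convergence $\sum_ke_k(f^\epsilon-f)\to0$.

Extend $f^\epsilon-f$ by Lemma \ref{l.whitney}, multiply by a fixed cutoff in $C_c^\infty(\Omega)$ equal to $1$ near the support of $\chi$, and add $\chi$.
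\end{proof}

\subsection{A welding calculation}\label{ss.welding}

This subsection is deterministic. The \textbf{exponent} of an arc $\eta$ at time $u$ is
$$\lim_{t\downarrow0}\frac{\log|\eta(u+t)-\eta(u)|}{\log t},$$
when the limit exists.

\begin{definition}\label{d.slide}
Let $V$ be a Jordan neighborhood of $\eta(0)$ that $\eta$ cuts into two Jordan domains, $V_-$ on its right and $V_+$ on its left. A \textbf{slide} of $\eta$ assigns to almost every small $s$ a regular arc $\eta_s$ and two continuous injections $\Phi_s^\pm:\overline{V_\pm}\to\C$, holomorphic in $V_\pm$. We require that $\Phi_s^-(V_-)$, $\Phi_s^+(V_+)$ and $\eta_s$ be disjoint, that $|\eta_s(u)-\eta_s(u')|$ be measurable in $s$, and that
$$\Phi_s^-(\eta(u))=\eta_s(u),\qquad\Phi_s^+(\eta(u))=\eta_s(u+s).$$
\end{definition}

\begin{proposition}\label{p.welding}
Suppose a regular, tame arc has a slide. Then for almost every $(s,u)$ near $(0,0)$, the exponent of $\eta_s$ at $u$ equals $1$ if it exists.
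\end{proposition}

\begin{proof}
We close up the two sides into disks, weld smoothed versions of them, and pass to the limit.

\medskip\noindent\textbf{1. Closing up the sides.}
Choose Jordan domains $U_\pm\subset V_\pm$, each bounded by a short subarc of $\eta$ around $\eta(0)$ and a polygonal arc. We take the first and last segments of the polygon to run from a point of $V_\pm$ to a nearest point of $\eta$. Then only $O(1)$ squares of each level have $B_{10}(S)$ meeting both parts of the boundary, and these are within $O(2^{-k})$ of a junction.

Parametrize $\partial U_\pm$ by $\R/\Z$, using the parameter of $\eta$ on the subarc and constant speed on the polygon. Let $\pi_\pm:\partial U_\pm\to\R/\Z$ be the inverse maps. They are H\"older continuous, with exponent $\beta$ say. Fix a small $\delta$ such that both subarcs contain $\eta([-10\delta,10\delta])$.

For $t<\delta/2$, choose a smooth $\chi_t$ on $\R/\Z$ equal to $0$ on $[-\delta,0]$ and to $1$ on $[t,\delta]$. We take $|\chi_t'|\leq C/t$ on $[0,t]$ and $|\chi_t'|\leq C$ elsewhere. Let $\mathcal E_t^\pm(u)$ be the Dirichlet energy in $U_\pm$ of the harmonic extension of $\chi_t(\pi_\pm-u)$. We claim that along some sequence $t\to0$,
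\begin{equation}\label{e.energy}
\|\mathcal E_t^\pm\|_{L^2(\R/\Z)}\leq C\log(1/t).
\end{equation}
Indeed, the oscillation of $\chi_t(\cdot-u)$ on an interval $I$ is at most $C(|I|+|I\cap[u,u+t]|/t)$. Let $\overline\NN_k$ be $\NN_k+C$ on the subarc and $C$ elsewhere. The constant accounts for the polygon and the junctions, and we get
$$e_k\bigl(\chi_t(\pi_\pm-u)\bigr)\leq2^{-\beta k+o(k)}+C\min\Bigl(1,\frac{2^{-\beta k}}t\Bigr)\,\frac1t\int_u^{u+t}\overline\NN_k .$$
Take $t=2^{-\beta N/2}$. The terms with $k>N$ have bounded sum by regularity. By tameness, the sum of the others has $L^2$ norm $O(N)$ for infinitely many $N$. Lemma \ref{l.whitney} gives \eqref{e.energy}.

\medskip\noindent\textbf{2. Smooth weldings.}
Identify each $U_\pm$ conformally with the unit disk. Lemma \ref{l.whitney} shows in the same way that $e^{2\pi i\pi_\pm}\in H^{1/2}$. Thus $\pi_\pm$ is a linear function of the angle plus a continuous periodic $H^{1/2}$ function.

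Convolving with Poisson kernels gives analytic diffeomorphisms $\pi_\pm^j$, with $\pi^j_\pm-\pi_\pm\to0$ uniformly and in $H^{1/2}$. Apply dominated convergence to the Douglas integral for the $H^{1/2}$ norm. For every smooth $f$ this gives
\begin{equation}\label{e.composition}
f\circ\pi_\pm^j\to f\circ\pi_\pm\quad\text{in }H^{1/2},
\end{equation}
with norms bounded in terms of $\|f\|_{C^1}$.

For $\im s\geq0$, attach $U_-$ and $U_+$ to the flat cylinder $\{0\leq\im w\leq\im s\}/\Z$. For real $u$, we glue the point $w=u$ to $(\pi_-^j)^{-1}(u)$ and the point $w=u+s$ to $(\pi_+^j)^{-1}(u)$. The result is a sphere $X_s^j$. Let $z_1,\dots,z_4$ be the images of $w$, $w+t$, $w+\delta$, $w-\delta$ under a uniformizing map, and put
$$G_t^j(s,w)=\frac{(z_1-z_2)(z_3-z_4)}{(z_2-z_3)(z_4-z_1)}.$$

This cross-ratio is a nonvanishing holomorphic function of the two variables $w$ and $s-w$, each ranging over $\{\im\geq0\}/\Z$. This follows from the holomorphic dependence of uniformization on parameters \cite{AB}: stretching the cylinder affinely gives a Beltrami coefficient that is holomorphic in $s$. Since the gluing maps are analytic, the cylinder extends a little into $U_\pm$. So $G_t^j$ is holomorphic up to the boundary, and $\log|G_t^j|$ is bounded for fixed $j,t$ by Koebe's distortion theorem.

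If both variables have imaginary part $y$, then the four points are at the center of a flat cylinder of height $2y$. Koebe's theorem then gives $\log|G_t^j|=\log t+O_y(1)$, uniformly in $j$. Let $P_y$ be the product Poisson kernel at height $y$ in the variables $(u,s-u)$. Restricting $G^j_t$ to real $(s,u)$, we conclude that
\begin{equation}\label{e.poisson}
P_y*\log|G_t^j|=\log t+O_y(1).
\end{equation}

We also need bounds at real $(s,u)$. Suppose a function on the sphere equals $0$ on a continuum containing $z_4,z_1$ and $1$ on a continuum containing $z_2,z_3$. Send $z_3$ to infinity and integrate over circles about $z_1$. This shows that the energy of the function is at least $c\log(1/|G_t^j|)$.

Apply this to the harmonic extensions of $\chi_t(\pi_-^j-u)$ and $\chi_t(\pi_+^j+s-u)$, which agree on the seam. The same argument, with a fixed smooth function separating $[u,u+t]$ from $[u+\delta,u+1-\delta]$, shows that $\log|G_t^j|\leq C$.

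Let $g_t$ be a weak-$*$ subsequential limit of $-\log|G_t^j|$ as $j\to\infty$. By \eqref{e.composition},
$$-C\leq g_t(s,u)\leq C\bigl(\mathcal E_t^-(u)+\mathcal E_t^+(u-s)\bigr).$$
So $g_t/\log(1/t)$ is bounded in $L^2$ along the sequence in \eqref{e.energy}. By \eqref{e.poisson}, every weak limit has all its Poisson averages equal to $1$. Therefore, along that sequence,
\begin{equation}\label{e.weak}
g_t/\log(1/t)\rightharpoonup1\quad\text{weakly in }L^2((\R/\Z)^2).
\end{equation}

\medskip\noindent\textbf{3. Identifying the limit.}
Fix $|s|<\delta$ for which the slide is defined, and use $\Phi_s^\pm$ to regard $U_\pm$ as the two sides of $\eta_s$. Let $F^j$ uniformize $X^j_s$, with expansion $1/\zeta+O(\zeta)$ at the center of $U_-$. Outside a small closed disk $\Delta$ about that center, the $F^j$ are uniformly bounded. Being univalent, they also have bounded energy there.

Pass to a subsequence that converges on both sides, locally uniformly and weakly in $H^1$. The limit $F$ is univalent on $U_-$. We claim that it extends to a univalent function on the open set
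$$\Omega=(U_-\setminus\Delta)\cup\eta_s((-5\delta,5\delta))\cup U_+ .$$

Let $\chi\in H^1$ be continuous and compactly supported in $\Omega$, with $f=\chi\circ\eta_s$ smooth. By \eqref{e.composition}, we can correct $\chi$ on each side so that its boundary values become $f(\pi_-^j)$ and $f(\pi_+^j+s)$. The corrections can be taken to vanish near $\Delta$ and to tend to zero in $H^1$.

The corrected function $\chi^j$ lies in $H^1(X_s^j)$, so $\int dF^j\wedge d\chi^j=0$. In the limit, $\int_\Omega F'\,dz\wedge d\chi=0$. By Lemma \ref{l.density} this holds for all test functions $\chi$. Hence the $L^2$ function $F'$ is holomorphic on $\Omega$. Near the arc, therefore, $F=\widehat F+c_\pm$ on $U_\pm$, with $\widehat F$ holomorphic across the arc.

For smooth $f$ supported in $(-5\delta,5\delta)$, the measures $f(\pi_-^j)\,d\pi_-^j$ converge strongly in $H^{-1/2}$, by \eqref{e.composition} applied to a primitive of $f$. The same holds on the other side. So the restriction of $F^j$ to the seam, as a function of $u$, converges weakly both to $\widehat F\circ\eta_s+c_-$ and to $\widehat F\circ\eta_s+c_+$. Thus $c_-=c_+$, and $F$ is holomorphic on $\Omega$. Applying the same argument to $|F^j|^2$ upgrades the convergence on the seam to $L^2_{\rm loc}$.

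By Hurwitz's theorem $F$ is injective off the arc. Since the arc has zero area, the open mapping theorem shows that $F$ is injective on $\Omega$. This proves the claim.

Koebe's theorem now gives a constant $C(s)$, independent of $t$ and of the subsequence, with the following property. On $|u|<\delta$, the functions $|G_t^j(s,\cdot)|$ converge in measure along the subsequence to a limit within a factor $e^{C(s)}$ of $|\eta_s(u+t)-\eta_s(u)|$. Every subsequence contains such a subsequence. It follows that
$$\bigl|\,g_t(s,u)+\log|\eta_s(u+t)-\eta_s(u)|\,\bigr|\leq C(s)$$
for almost every $(s,u)\in(-\delta,\delta)^2$. So $g_t/\log(1/t)$ tends to the exponent almost everywhere on the set where the exponent exists. Comparing with \eqref{e.weak} completes the proof.
\end{proof}

\subsection{Sliding in the Brownian sphere}\label{ss.sliding}

We recall the construction of the Brownian sphere. A normalized Brownian excursion $\zeta$ codes a tree. Given $\zeta$, let $Z_t$, for $t\in\R/\Z$, be Brownian motion indexed by this tree. Put
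$$D^\circ(t,t')=Z_t+Z_{t'}-2\max\Bigl(\min_{[t,t']}Z,\ \min_{[t',t]}Z\Bigr).$$
The metric is the infimum of sums of $D^\circ$ along chains, in which jumps between times coding the same tree vertex are free. Let $\mathbf p$ be the quotient map. The measure $\mu$ is the image of Lebesgue measure. We use the following almost sure facts.
\begin{enumerate}
\item $\mathbf p(t)=\mathbf p(t')$ if and only if $t,t'$ code the same vertex or $D^\circ(t,t')=0$ \cite{LG1}.
\item A one-sided local minimum of $Z$ is a leaf, meaning that no other time codes the same vertex \cite[Lemma 3.2]{LP}.
\item $Z$ has a unique minimum time $t_*$. The points $\mathbf p(0)$ and $\mathbf p(t_*)$ are distributed as independent samples from $\mu$. The unique geodesic between them is $\eta(u)=\mathbf p(T_u)=\mathbf p(T_u')$, where $T_u$ and $T_u'$ are the first and last times in $[0,1]$ at which $Z=-u$ \cite{LG2}.
\end{enumerate}

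\begin{proposition}\label{p.exponent}
Almost surely, for every geodesic and almost every time $u$, the exponent at $u$ equals $1$ if it exists.
\end{proposition}

\begin{proof}
By (B3) it suffices to treat the geodesic $\eta$ above. We embed the sphere as in (B1), using three independent uniform times. The exponent does not depend on the embedding.

For rationals $t_0$ and $h_1<h_2<\zeta_{t_0}$, define a \textbf{ramp} $\rho$ on the tree. It increases linearly from $0$ to $1$ between heights $h_1$ and $h_2$ on the ancestral line of $t_0$, and is locally constant off that segment. Given $\zeta$, it is a Cameron--Martin direction for $Z$. So $Z^s=Z-s\rho$ defines a Brownian sphere whose law is equivalent to the original one. Denote its quotient map and geodesic by $\mathbf p_s$ and $\eta_s$.

Fix $u_0$ such that $-u_0$ is not a local minimum value of $Z$, and let $T,T'$ be the corresponding times. They are distinct leaves, so some ramp is $0$ near $T$ and $1$ near $T'$. We show that this ramp produces a slide of $\eta$ at $u_0$.

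Choose small intervals $I=[T-\epsilon,T+\epsilon]$ and $I'=[T'-\epsilon,T'+\epsilon]$, avoiding $t_*$, on which $\rho$ takes these values. For some $a>0$ the following hold.
\begin{itemize}
\item $Z>-u_0+3a$ before $I$ and after $I'$.
\item $Z$ goes below $-u_0-3a$ in the right half of $I$ and in the left half of $I'$.
\item $Z_{t_*}<\min_{I\cup I'}Z-3a$.
\end{itemize}
Choose smaller open intervals $I_1\ni T$ and $I_1'\ni T'$ on which $|Z+u_0|<a$. Since $T,T'$ are leaves, we can arrange that all times tree-equivalent to a time of $I_1$ or $I_1'$ lie in the interior of $I$ or $I'$ respectively.

Let $|s|<a$. On $I\times I$, both the tree equivalence and $D^\circ$ are independent of $s$. Call $t\in I_1$ a record if $Z_t=\min_{[0,t]}Z$. This condition is independent of $s$, and it holds exactly when $\mathbf p_s(t)\in\eta_s$.

If $t\in I_1$ is not a record, the conditions above show that its $\mathbf p_s$-class lies in the interior of $I$. The class is then independent of $s$. By compactness, short chains starting near such a point use only times in $I$, so nearby distances are also independent of $s$. The same statements hold for $I_1'$, with time reversed.

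The preimage of $\eta(u_0)$ is $\{T,T'\}$. So we can choose a Jordan neighborhood $V$ of this point, cut in two by $\eta$, with $\mathbf p^{-1}(\overline V)\subset I_1\cup I_1'$. The points of $V\setminus\eta$ coded by $I_1$ and those coded by $I_1'$ form disjoint open sets. Both are nonempty because $\mu(\eta)=0$, so they are the two sides $V_-$ and $V_+$. After reflecting the plane we may assume that $V_-$ is on the right.

The maps $\Phi_s^\pm:\mathbf p(t)\mapsto\mathbf p_s(t)$, defined using $I_1$ and $I_1'$ respectively, are continuous injections of $\overline{V_\pm}$. On $V_\pm$ they are measure-preserving local isometries, whose images are open and disjoint from each other and from $\eta_s$. Since $Z^s=Z$ on $I$ and $Z^s=Z-s$ on $I'$,
$$\Phi_s^-(\eta(u))=\eta_s(u),\qquad\Phi_s^+(\eta(u))=\eta_s(u+s).$$

Suppose that both spheres have the almost sure properties of Section \ref{ss.metric} and Lemma \ref{l.regular}. Then each $\Phi_s^\pm$ is conformal or anticonformal. Reflect the second embedding if necessary to make $\Phi_s^-$ holomorphic. Then $\Phi_s^+$ maps the left side to the left side and preserves the direction of the arc, so it is holomorphic too. This is a slide in the sense of Definition \ref{d.slide}.

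Now fix a ramp, and write $Z=Z^\perp+x\rho$ with $x$ Gaussian and independent of $Z^\perp$ given $\zeta$. For almost every $(\zeta,Z^\perp)$, Lebesgue almost every $x$ gives a sphere with all the required properties. Call $(x,u)$ bad if the exponent at $u$ exists and differs from $1$.

By Proposition \ref{p.welding}, almost every pair $(x,u_0)$ to which the ramp is adapted has a neighborhood in which the bad pairs form a null set. Countably many such neighborhoods cover these pairs. There are countably many ramps, so Fubini's theorem finishes the proof.
\end{proof}

\subsection{Zooming in}\label{ss.zoom}

We return to the settings of Section \ref{ss.attraction}. Fix a window of $J$ consecutive levels, all at least $k_0$. In case (L) we require the window to be $n-J,\dots,n-1$, and $a_j$ to be constant for $n-J<j\leq n$.

Choose $k$ uniformly from the window. Independently, choose $(W,z)$ from the probability measure proportional to $\PP(dW)\,\ell(dz)$. In case (P) we restrict $z$ to $S_0$ and assume $\E\ell(S_0)>0$. We call the resulting law an \textbf{experiment}. We use the same word for a mixture of such laws of type (L) with common $J$ and $\tau$. Put
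$$X_j=\frac{\psi_{k+j}(z)}{\log2},\qquad\alpha=Q-\frac1\xi=-\frac1{\sqrt6}.$$

\begin{proposition}\label{p.zoom}
Let $\mathbf Q_i$ be experiments with $J_i\to\infty$ and $\tau_iJ_i\to0$. Suppose they are all of type {\rm(L)}, or all of type {\rm(P)} with the same $x,y,S_0$. Then the $X_j$ are bounded in $L^2$, uniformly in $i$ and $j$ for large $i$. Along a subsequence, $(X_j)_{j\geq1}$ converges in law to a stationary sequence whose ergodic averages tend to $\alpha$ almost surely.
\end{proposition}

\begin{proof}
The $L^2$ bound comes first. Let $S$ be the level $k$ square containing $z$. Rescale it to the unit square $S_*$ centered at $0$, and divide lengths by $\sigma(S)$. We record the following data.
\begin{enumerate}
\item The rescaled fine noise of $S$, completed by independent noise to a planar noise $W'$. Let $\psi'$ be the associated field.
\item The rescaled function $f=\varphi_{\leq k}-\varphi_{\leq k}(z_S)$ on the disk of radius $100$. It has Lipschitz constant $g(S)$.
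\item The rescaled restriction $m$ of $\ell$ to $S$, and the rescaled point, still called $z$.
\end{enumerate}
Given $(W',f,m)$, the point $z$ has law $m/|m|$.

Near $S_*$ the rescaled metric is $D_{\psi'+f+e}$, where $e$ is the remaining perturbation. We have $|e|\leq\xi^{-1}\tau_iJ_iM$, where $M=\sup_jj^{-1}\sup_{|w|\leq10}|\psi'_{\leq j}(w)|$ has Gaussian tails under $\PP$. By \eqref{e.lengthbound},
$$\ell(S)\leq w(S)\,e^{-g(S)}\,Y(W'),$$
where $Y$ does not depend on $i$ and has all moments. Since $W'$ is independent of $(w(S),f)$ under $\PP$, Lemma \ref{l.attraction} gives
\begin{equation}\label{e.domination}
\mathbf Q_i(dW',df)\leq Y(W')\,\PP(dW')\,e^{-\operatorname{Lip}f}\nu_i(df),
\end{equation}
for measures $\nu_i$ of bounded mass. This proves the $L^2$ bound. The lemma also gives $\mathbf Q_i(|m|\leq\epsilon)\leq C\epsilon$.

It follows that the layers of $\psi'$, the metric $D_{\psi'}$, and $f,m,z$ are jointly tight, and that $e\to0$ in probability. Let $\mathbf Q$ be a subsequential limit. Under $\mathbf Q$, the measure $m$ is nonzero and $z$ has conditional law $m/|m|$. By \eqref{e.domination}, the law of $(\psi',f)$ is absolutely continuous with respect to a product of the law of $\psi$ and a measure on Lipschitz functions. So (B3) and Proposition \ref{p.exponent} hold for $D=D_{\psi'+f}$.

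We next check that $m$ lives on geodesics. Before the limit, let $r_0$ be a quarter of the rescaled crossing distance of $A_{1,2}(S_*)$. The minimizer is isometrically embedded and leaves $B_2(S_*)$ in both directions. This has two consequences.
\begin{itemize}
\item Metric balls of radius $r<r_0$ centered in $S_*$ have $m$-mass at most $4r$.
\item Every point of the support of $m$ is the midpoint of a geodesic of length $2r_0$.
\end{itemize}
Weyl scaling is jointly continuous in the length metric and the scaling function, so both properties hold for $D$ under $\mathbf Q$.

By the second property and (B3), the support of $m$ is covered by the interiors of countably many geodesics. By the first, $m$ is absolutely continuous with respect to length on each of them. Hence $z=\eta(u)$ for a geodesic $\eta$ and a time $u$ at which the conclusion of Proposition \ref{p.exponent} holds.

Under $\mathbf Q_i$, shifting the sequence $(X_j)$ changes its law by at most $1/J_i$ in total variation. So the sequence is stationary under $\mathbf Q$. By Birkhoff's theorem, $\psi'_{\leq k}(z)/(k\log2)$ converges to a random limit $\Theta$, and $\Theta\leq2<Q$.

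By \eqref{e.times}, the exponent of $\eta$ at $u$ then exists and equals $1/(\xi(Q-\Theta))$. It must be $1$, so $\Theta=\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}

Let $\gamma'$ be close to $\gamma$, with parameters $\xi'=\xi+\theta$ and $Q'$. Define $\mathsf F(\xi')=\xi'Q'$. Let $\LL_n$ be the length of the shortest noncontractible loop for $D_\psi$ when the length element is multiplied by $e^{\theta\psi_{\leq n}}$. This is case (L) with $a_j=\theta$ for $j\leq n$.

\begin{lemma}\label{l.exponentlink}
As $n\to\infty$, $\ n^{-1}\log_2\E\LL_n\to\mathsf F(\xi+\theta)-\mathsf F(\xi)$.
\end{lemma}

\begin{proof}
Let $\LL'$ be the length of the shortest noncontractible loop for the $\gamma'$-LQG metric of $\psi$. Let $S$ have level $n$. Up to random factors with bounded moments of all orders, the distances across and around $A_{1,2}(S)$ in the two metrics are
$$2^{-n\mathsf F(\xi)}e^{\xi'\psi_{\leq n}(z_S)}\qquad\text{and}\qquad2^{-n\mathsf F(\xi')}e^{\xi'\psi_{\leq n}(z_S)}.$$
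Let $Y_n\geq1$ be the largest of all these factors and their reciprocals. Then $\E Y_n^p=2^{o(n)}$ for each $p$.

Take a noncontractible loop. Its length in either metric is at least a constant times the sum of $\acr A_{1,2}(S)$ over the squares it meets. Surround each of these squares by a nearly shortest simple loop in $A_{1,2}(S)$ for the other metric.

The enclosed Jordan domains cover the original loop, and any two maximal ones that overlap have intersecting boundaries. So the union of the small loops contains a noncontractible loop, and hence a simple one. Its length is at most the sum of their lengths.

Thus $\LL_n$ and $2^{n(\mathsf F(\xi')-\mathsf F(\xi))}\LL'$ are within a factor $CY_n^2$ of each other. At level $0$, the same two constructions show that $\LL'$ has all positive and negative moments. The lemma follows from H\"older's inequality.
\end{proof}

Fix $\theta\neq0$ small and let $J=\lfloor|\theta|^{-1/2}\rfloor$. For $\lambda\in[0,1]$, let $\LL_{n,\lambda}$ be the minimal length when the length element is multiplied by
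$$\exp\bigl(\theta\psi_{\leq n}+\lambda\theta\psi_{(n,n+J]}\bigr).$$
This is again case (L), and it interpolates between $\LL_n$ and $\LL_{n+J}$. It is a Lipschitz function of $\lambda$. Wherever it is differentiable, its derivative agrees with that of the length of the minimizer, namely $\theta\int\psi_{(n,n+J]}\,d\ell$. Therefore
$$\log\E\LL_{n+J}-\log\E\LL_n=\theta\int_0^1\frac{\E\int\psi_{(n,n+J]}\,d\ell}{\E\LL_{n,\lambda}}\,d\lambda .$$

Sum over $n=0,J,\dots,(N-1)J$, and divide by $\theta NJ\log2$. On the right we obtain the mean of $X_1$ in an experiment with window length $J$ and $\tau=|\theta|$. By Lemma \ref{l.exponentlink}, the left side tends as $N\to\infty$ to
\begin{equation}\label{e.quotient}
\frac{\mathsf F(\xi+\theta)-\mathsf F(\xi)}\theta .
\end{equation}

Now take any sequence $\theta_i\to0$. Choose $N_i$ so large that the mean of $X_1$ is within $1/i$ of \eqref{e.quotient}. Proposition \ref{p.zoom} applies, since $J_i\to\infty$ and $|\theta_i|J_i\to0$. Along a subsequence, these means converge to the mean of a stationary sequence whose ergodic averages tend to $\alpha$. That mean is $\alpha$. As the sequence $\theta_i$ was arbitrary,
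\begin{equation}\label{e.derivative}
\mathsf F'(\xi)=Q-\frac1\xi .
\end{equation}

It remains to change variables. Since $Q'=\mathsf F(\xi')/\xi'$, equation \eqref{e.derivative} gives $dQ/d\xi=-1/\xi^2=-6$. Also $dQ/d\gamma=\frac12-\frac2{\gamma^2}=-\frac14$. Hence $d\xi/d\gamma=1/24$, and
$$\frac{d}{d\gamma}\,d_\gamma=\frac1\xi-\frac{\gamma}{24\,\xi^2}=\sqrt6-\frac1{\sqrt6}=\frac5{\sqrt6}.$$
Finally $d\cc/d\gamma=3Q=15/\sqrt6$, which gives the slope $1/3$ in $\cc$. \qed

\subsection{Proof of Theorem \ref{t.makarov}}

Consider case (P), with the window consisting of the levels $k_0,\dots,N-1$. For fixed $L$, the average $\psi_{\leq N}(z)/(N\log2)$ differs by $o(1)$ in $L^1$ from the average of $(X_1+\dots+X_L)/L$ over $k$ in the window.

By Proposition \ref{p.zoom}, any sequence of values of $N$ has a subsequence along which
$$\limsup_N\ \mathbf E\Bigl|\frac{\psi_{\leq N}(z)}{N\log2}-\alpha\Bigr|\leq\mathbf E_{\mathbf Q}\Bigl|\frac{X_1+\dots+X_L}L-\alpha\Bigr|\qquad\text{for all }L.$$
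Here $\mathbf E$ denotes the length-biased expectation. The right side tends to zero as $L\to\infty$. Since $\xi(Q-\alpha)=1$, \eqref{e.times} shows that $\log\ell(B(z,r))/\log r\to1$ in measure.

By (B3) and a diagonal argument, every sequence $r\to0$ then has a deterministic subsequence with the following property. Almost surely, the convergence holds along it at almost every point of every geodesic. This property is local, so it also holds for the whole-plane GFF, and the theorem follows. \qed

\section{Random planar maps}\label{s.maps}

In the inventory model of \cite{She}, a fraction $p=\sqrt q/(2+\sqrt q)$ of the orders is flexible. The value $q=1$, or $p=1/3$, gives uniform planar maps.

Two results tie $d_\gamma$ to this model, for $\gamma\in(\sqrt2,2)$ with $q=2+2\cos(\pi\gamma^2/2)$. First, the Brownian limit of the inventory trajectory defines a mated-CRT map, in which the ball of radius $r$ has $r^{d_\gamma+o(1)}$ vertices \cite{DG}. Second, the preprint \cite{OA2} shows that FK maps with rescaled graph distance converge in the Gromov--Hausdorff--Prokhorov sense to the $\gamma$-LQG sphere. That sphere has Hausdorff dimension $d_\gamma$. Neither result was used in Section \ref{s.proofs}.

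\begin{corollary}
As $q\to1$, the dimension associated with critical FK planar maps is
$$d_\gamma=4+\frac{5}{4\sqrt3\,\pi}(q-1)+o(q-1)=4+\frac{15\sqrt3}{4\pi}\Bigl(p-\frac13\Bigr)+o\Bigl(p-\frac13\Bigr).$$
There is $\epsilon>0$ such that $d_\gamma>d_\gamma^{\rm W}$ for $q\in(1-\epsilon,1)$ and $d_\gamma<d_\gamma^{\rm W}$ for $q\in(1,1+\epsilon)$.
\end{corollary}

\begin{proof}
At $q=1$ we have $dq/d\gamma=2\sqrt2\,\pi$ and $dp/dq=1/9$. Watabiki's formula has value $4$ and slope $36/(7\sqrt6)>5/\sqrt6$ at $\gamma=\sqrt{8/3}$. Both statements now follow from Theorem \ref{t.main}.
\end{proof}

\appendix
\section{Background: context and open questions}

The problem of finding $d_\gamma$ is often posed in terms of Liouville first passage percolation, whose distance exponent is $\lambda(\xi)=1-\xi Q$ \cite{DG,GP1}. In this language Watabiki's formula reads $\lambda=\xi^2$, and the Ding--Gwynne formula reads $\lambda=\xi/\sqrt6$. Equation \eqref{e.derivative} says that the tangent to $\lambda$ at $\xi=1/\sqrt6$ passes through the origin. The Ding--Gwynne formula is exactly this tangent line, which helps to explain why it fits the simulations of \cite{BB} so well near pure gravity.

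Theorem \ref{t.makarov} concerns a measure and not its support. Fan and Goswami \cite{FG} proved that an LQG geodesic, as a set, has Euclidean Hausdorff dimension greater than one. The situation resembles that of harmonic measure, which has dimension one on every Jordan curve, however rough the curve is \cite{Mak}.

We have not determined $d_\gamma$ at any new value of $\gamma$, and our argument gives no explicit value for $\epsilon$ in the corollary. Heuristically, when $\cc\neq0$ the loops cross a geodesic and couple its two sides, so we see no reason for sliding to preserve the measure class. The next question is whether $\lambda$ has a nonzero second derivative at $1/\sqrt6$. If it does, the Ding--Gwynne formula also fails near pure gravity.

\end{document}
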